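\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\d{\mathrm{d}}
\def\sd{{\mathsf d}}
\def\ve{\varepsilon}
\def\wh{\widehat}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\TT{{\mathbb T}}
\def\SS{{\mathbb S}}
\def\VV{{\mathbb V}}
\def\CF{{\mathcal F}}
\def\CP{{\mathcal P}}
\def\CT{{\mathcal T}}
\def\CV{{\mathcal V}}

\begin{document}

\title[Positive cubature rules of optimal size]
{Positive cubature rules of asymptotically optimal size on the sphere, the conic surface and planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Each node of a cubature rule on a two-dimensional domain carries three parameters. This suggests that a rule of degree $n$ should need one third as many nodes as the dimension of the space $\Pi_n$ of polynomials that it integrates. We prove that this count is asymptotically attainable. On the sphere, the conic surface, the disk, the triangle and the square, every doubling measure with almost everywhere positive density has exact cubature rules with positive weights and at most $(\frac13+o(1))\dim\Pi_n$ nodes. For generic weight functions the constant $\frac13$ is best possible. Even for the area measure, the constant previously known was $\frac12$.

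The proof constructs a nondegenerate periodic rule of almost critical density by superimposing layers of very light nodes on a hexagonal lattice. That rule is then transplanted to the domain and corrected by means of a Marcinkiewicz--Zygmund inequality with derivatives.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Positive cubature rules turn the continuous objects of polynomial approximation into discrete ones, and the cost of doing so is their number of nodes. The first subsection recalls what is known about this number, the second states our results, and the third explains how the paper is arranged.

\subsection{Background}

Let $K$ be a compact domain or surface and let $\Pi_n(K)$ be the space of real polynomials of degree at most $n$ restricted to $K$. A positive cubature rule of degree $n$ for a measure $\mu$ on $K$ is an identity
$$
 \int_K p\,\d\mu=\sum_{j=1}^N w_j\,p(x_j),\qquad p\in\Pi_n(K),
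$$
with $x_j\in K$ and $w_j>0$. We write $N_n(\mu)$ for the least possible $N$. In \cite{Xu}, Xu established such rules for doubling weights on conic domains, and more generally on homogeneous spaces that admit highly localized kernels, and used them to build tight polynomial frames. His rules, like their predecessors on the sphere \cite{MNW,Dai}, have $O(\dim\Pi_n)$ nodes, with an unspecified constant. Our subject is that constant, for two-dimensional $K$.

The classical bounds are $\dim\Pi_{\lfloor n/2\rfloor}\le N_n(\mu)\le\dim\Pi_n$; see \cite{Stroud,Tch}. They place the ratio $N_n(\mu)/\dim\Pi_n$ asymptotically between $\frac14$ and $1$. The value $\frac14$ is reached for certain exceptional weights, such as the product Chebyshev weight on the square \cite{MP}. For the area measure on the sphere, the disk, the triangle or the square, products of Gaussian rules give $\frac12$, and we know of no smaller constant that has been proved. For an arbitrary measure in the plane, Riener and Schweighofer \cite{RS} obtained $\frac34$.

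A rule with $N$ nodes has $3N$ parameters and must satisfy $\dim\Pi_n$ equations. For this reason McLaren \cite{McL} measured a rule on the sphere by its \emph{efficiency} $\dim\Pi_n/(3N)$, and efficiency one has since served as the target of numerical constructions. Rules of efficiency close to one have been computed up to high degree on the sphere \cite{LL,AB} and on the triangle and the square \cite{XG}. The equations are nonlinear, however, and counting parameters does not show that they have a real solution, still less one with positive weights.

The closest recent work is that of Huang \cite{Huang}. He identifies polynomial spaces on symmetric convex bodies locally with Paley--Wiener spaces and studies how many nodes are needed for \emph{approximate} discretization of the $L^2$ norm. For exact rules he proves lower bounds. In particular, he shows that there is an analytic multiple of the Chebyshev weight on the square for which, in our normalization, the ratio is asymptotically at least $\frac13$.

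\subsection{New contributions}

We consider five domains. Each is the quotient of $M=\SS^2$ or $M=\TT^2=\RR^2/2\pi\ZZ^2$ by a finite group $G$ of sign changes, under a map $\pi:M\to K$:
\begin{center}
\begin{tabular}{l|c|c|c}
$K$ & $M$ & $\pi$ & $|G|$\\ \hline
sphere & $\SS^2$ & $u$ & $1$\\
disk & $\SS^2$ & $(u_1,u_2)$ & $2$\\
triangle & $\SS^2$ & $(u_1^2,u_2^2)$ & $8$\\
conic surface $\VV_0^3$ & $\SS^2$ & $(u_1^2-u_2^2,\,2u_1u_2,\,u_1^2+u_2^2)$ & $4$\\
square & $\TT^2$ & $(\cos u_1,\cos u_2)$ & $4$
\end{tabular}
\end{center}
The intrinsic distance on $K$ is $\sd_K(\pi u,\pi v)=\min_{g\in G}\sd(u,gv)$, where $\sd$ is the geodesic distance on $M$. For the disk and the conic surface this is the distance used in \cite{Xu}. A nonzero finite measure is \emph{doubling} if $\mu(B(x,2r))\le c\,\mu(B(x,r))$ for all balls of this distance. The area measure and the classical Jacobi type weights on these domains are doubling. By the \emph{density} of $\mu$ we mean the density of its absolutely continuous part with respect to area.

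\begin{thm}\label{thm:main}
Let $K$ be one of the five domains, and let $\mu$ be a doubling measure on $K$ whose density is positive almost everywhere. Then
$$
 \limsup_{n\to\infty}\frac{N_n(\mu)}{\dim\Pi_n(K)}\le\frac13 .
$$
\end{thm}

Thus McLaren's efficiency one is asymptotically attained. On the sphere and the conic surface $(\frac13+o(1))n^2$ nodes suffice, and on the disk, the triangle and the square $(\frac16+o(1))n^2$ nodes suffice. On the sphere the rules may also be required to be invariant under any finite group that preserves $\mu$; see Theorem \ref{thm:invariant}. The constant cannot be lowered.

\begin{thm}\label{thm:generic}
Let $K$ and $\mu$ be as in Theorem \ref{thm:main}. For all $w$ in a dense $G_\delta$ subset of the positive continuous functions on $K$,
$$
 \lim_{n\to\infty}\frac{N_n(w\mu)}{\dim\Pi_n(K)}=\frac13 .
$$
\end{thm}

The lower bound here is the familiar count of parameters. All the difficulty lies in Theorem \ref{thm:main}, whose proof has two parts.

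\subsubsection{A periodic rule}
At the scale $1/n$, a spherical polynomial resembles a function whose spectrum lies in a disk. A hexagonal lattice integrates such functions exactly, and it does so with fewer nodes than the parameter count predicts. For that very reason it is a singular solution of the cubature equations and cannot be adjusted to the curvature or to the weight. The obstruction consists of the functions with double zeros on the lattice, and these are described by three spectra in the shape of lenses.

We remove the obstruction by adding nodes of much smaller weight along lines. Two families of lines eliminate two of the lenses, using two of the three parameters of each new node. The parameters that are left over are just enough to eliminate the third lens. The outcome is a \emph{nonsingular} solution in which almost no parameter is wasted. The degeneration of nodes used for the third lens is in the spirit of the Horace method \cite{AH}.

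\subsubsection{Transplantation}
Scaled copies of the periodic rule form an approximate rule on $M$. Nonsingularity yields a Marcinkiewicz--Zygmund inequality that involves values and gradients, and with it Newton's method makes the rule exact. Several known ideas enter here: the maximal function of \cite{Dai,Xu}, Beurling's method of weak limits \cite{Beu}, the passage to local band-limited limits that is also the basis of \cite{Huang}, and the duality between sampling inequalities and cubature from \cite{MNW}.

\subsection{Organization and convention}
The periodic rule is constructed in Section \ref{sec:torus} and transplanted in Section \ref{sec:transfer}. The two theorems above are deduced in Section \ref{sec:domains}. The spectrum of a function is the support of its distributional Fourier transform. The letters $c$ and $C$ stand for positive constants that may differ between occurrences, and $A\sim B$ means $cB\le A\le CB$.

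\section{Cubature rules on the torus}\label{sec:torus}

This section treats trigonometric polynomials on $\TT^2$, with coordinates $(x,y)$ and frequencies $(j,k)$. The first subsection shows how rules of different orders of magnitude can be superimposed. The second treats lattices and settles the case of a square spectrum. The next three deal with an elliptic spectrum, and the last one restates the results in the form needed later.

\subsection{Regular null rules}

Let $W$ be a finite-dimensional space of real trigonometric polynomials. A \emph{null rule} for $W$ is a finite list of nodes $z_i\in\TT^2$, with repetitions allowed, and weights $w_i>0$ such that $\sum_i w_if(z_i)=0$ for all $f\in W$. For $X\subset\TT^2$ put
$$
 W[X]=\{f\in W:\ f=0\text{ and }\nabla f=0\text{ on }X\}.
$$
A null rule with node set $X$ is \emph{regular} if $W[X]=\{0\}$. Let $r(W)$ be the least number of nodes of a regular null rule for $W$, with $r(\{0\})=0$.

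\begin{lem}\label{lem:stack}
Suppose that all functions in $W$ have mean zero. Then
\begin{enumerate}
\item[(i)] $r(W)\le2\dim W$;
\item[(ii)] if $W$ has a null rule with $N$ nodes and node set $X$, then
$$r(W)\le N+r(W[X]).$$
\end{enumerate}
\end{lem}

\begin{proof}
No nonzero $f\in W$ is nonnegative. Hence $0$ is an interior point of the convex hull of the point evaluations in $W^*$. By Steinitz's theorem \cite{DGK}, it is an interior point of the convex hull of at most $2\dim W$ of them. These evaluations span $W^*$ and satisfy a linear relation with positive coefficients, which proves (i).

For (ii), let $a$ be the vector of weights and nodes of a rule with $N$ nodes, and let $F(a)\in W^*$ be the functional that it defines. The given rule $a_0$ satisfies $F(a_0)=0$. Since its weights are nonzero, the range of $DF(a_0)$ is the annihilator of $W[X]$. Define $\widetilde F(b)\in W^*$ in the same way for rules with $r(W[X])$ nodes, and let $b_0$ be a regular null rule for $W[X]$. As $\widetilde F(b_0)$ annihilates $W[X]$, there is $\alpha_0$ with $DF(a_0)\alpha_0+\widetilde F(b_0)=0$. The map
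$$
 \Psi(\eta,\alpha,b)=\eta^{-1}F(a_0+\eta\alpha)+\widetilde F(b)
$$
extends smoothly to $\eta=0$, where it equals $DF(a_0)\alpha+\widetilde F(b)$. It vanishes at $(0,\alpha_0,b_0)$. Its derivative in $(\alpha,b)$ at this point is onto $W^*$, because $D\widetilde F(b_0)$ followed by restriction to $W[X]$ is onto.

By the implicit function theorem, for small $\eta>0$ there is a zero $(\alpha,b)$ of $\Psi(\eta,\cdot,\cdot)$, close to $(\alpha_0,b_0)$, at which the derivative is still onto. Take the rule $a_0+\eta\alpha$ together with the rule $b$, the weights of the latter being multiplied by $\eta$. This is a null rule for $W$, and it is regular because the derivative is onto.
\end{proof}

\subsection{Lattice rules}

For a bounded set $\Lambda\subset\RR^2$, let $\CT(\Lambda)$ be the space of complex trigonometric polynomials with frequencies in $\Lambda\cap\ZZ^2$. If $\Lambda=-\Lambda$, let $\CV_\Lambda$ be the space of real elements of $\CT(\Lambda)$ with mean zero.

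Let $\Gamma\subset\ZZ^2$ be a subgroup of index $N$ with $\Gamma\cap\Lambda=\{0\}$, and let $X\subset\TT^2$ be its annihilator, a group of $N$ points. Equal weights on $X$ form a null rule for $\CV_\Lambda$. Different cosets of $\Gamma$ give different characters of $X$. Therefore $f\in\CV_\Lambda$ belongs to $\CV_\Lambda[X]$ if and only if
\begin{equation}\label{eq:coset}
 \sum_{\xi\in S\cap\Lambda}\wh f(\xi)=0\quad\text{and}\quad
 \sum_{\xi\in S\cap\Lambda}\wh f(\xi)\,\xi=0\qquad\text{for every coset $S$ of $\Gamma$.}
\end{equation}
In particular, such an $f$ has no frequency in a coset $S$ for which $S\cap\Lambda$ is affinely independent.

\begin{prop}\label{prop:square}
If $\Lambda=(-3m,3m)^2$, then $r(\CV_\Lambda)\le12m^2=\frac13|\Lambda|$.
\end{prop}

\begin{proof}
The group $\Gamma$ generated by $(6m,0)$ and $(3m,2m)$ has index $12m^2$ and meets $\Lambda$ only at $0$. A coset meets $\Lambda$ in at most three consecutive horizontal rows, and in at most one point of each row. If there are three points, the outer two have the same abscissa and the middle one does not. Hence $S\cap\Lambda$ is always affinely independent, and the lattice rule is regular.
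\end{proof}

The main result of this section is the analogue for the ellipse
$$
 E=\{(j,k)\in\RR^2:\ j^2+3k^2<16m^2\},\qquad |E|=\frac{16\pi}{\sqrt3}\,m^2 .
$$

\begin{thm}\label{thm:ellipse}
As $m\to\infty$, $r(\CV_E)\le\frac13|E|+O(m)$.
\end{thm}

\subsection{The hexagonal lattice and three lenses}

Let $\Gamma$ be generated by $(2m,2m)$ and $(2m,-2m)$. For the norm whose open unit ball is $E$, this is a hexagonal lattice of minimal distance $1$. Its annihilator $X_*$ has $8m^2$ points. Put
$$
 s_1=\sin m(y-x),\qquad s_2=\sin m(y+x),\qquad s_3=\sin2mx,
$$
and let $L_1$, $L_2$, $L_3$ be the sets of those $\xi$ for which both points $\xi\pm v$ lie in $E$, where $v=(3m,m)$, $(3m,-m)$, $(0,2m)$, respectively.

\begin{lem}\label{lem:lenses}
Every $f\in\CV_E[X_*]$ has a representation
\begin{equation}\label{eq:rep}
 f=s_2s_3\,g_1+s_1s_3\,g_2+s_1s_2\,g_3,\qquad g_i\in\CT(L_i).
\end{equation}
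\end{lem}

\begin{proof}
We use the norm just introduced. Let $S$ be a coset of $\Gamma$. Distinct points of $S\cap E$ are at distance less than $2$, hence at distance $1$ or $\sqrt3$. If all distances are $1$, the set is affinely independent.

Otherwise, take two of its points at distance $\sqrt3$. Exactly four other points of $S$ are within distance $\sqrt3$ of both. Two of them complete the pair to a rhombus of side $1$. Each of the other two completes it to an equilateral triangle of circumradius $1$, which does not fit in $E$. So $S\cap E$ lies in a rhombus.

Any three vertices of a rhombus are affinely independent. By \eqref{eq:coset}, the coset therefore contributes to $f$ only if all four vertices lie in $E$, and then the four coefficients are equal up to alternating signs. The rhombus has one of three orientations. These are the orientations of the spectra of
\begin{align*}
 2s_2s_3&=\cos m(x-y)-\cos m(3x+y),\\
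 2s_1s_3&=\cos m(3x-y)-\cos m(x+y),\\
 2s_1s_2&=\cos2mx-\cos2my .
\end{align*}
Thus the coset contributes a multiple of one of these products times an exponential. The frequency of the exponential is the center of the rhombus, which lies in the corresponding $L_i$.
\end{proof}

We need the lengths of the vertical sections of the lenses. Let $\rho(t)=\sqrt{(16m^2-t^2)/3}$, and for $|u|\le m$ define
$$
 h(u)=\rho(3m+u)+\rho(3m-u)-2m,\qquad H(u)=2\rho(m+u)+2\rho(m-u)-8m .
$$
Both functions are even, concave and nonnegative. The sections of $L_1$ and $L_2$ over the abscissa $j$ are empty if $|j|\ge m$, and otherwise they lie in intervals of length $h(j)$. The section of $L_3$ is $\{|k|<\rho(j)-2m\}$. Hence $L_3\subset(-2m,2m)\times(-m,m)$, and $H(u)$ is the total length of the sections of $L_3$ over $u+m$ and $u-m$.

\begin{lem}\label{lem:majorize}
With integrals taken over $[-m,m]$,
$$
 \int h=\int H=A:=\tfrac13|E|-8m^2,\qquad
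 \int\min\{a,H\}\ge\int\min\{a,h\}\quad(a\ge0).
$$
\end{lem}

\begin{proof}
The first assertion follows from
$$
 \int_0^{2m}\rho=\Big(\frac{4\pi}{3\sqrt3}+2\Big)m^2,\qquad
 \int_{2m}^{4m}\rho=\Big(\frac{8\pi}{3\sqrt3}-2\Big)m^2 .
$$
The function $\psi=-\rho''$ is a positive multiple of $(16m^2-t^2)^{-3/2}$, so it is convex. Consequently
$$
 (H-h)''\ge2\psi(3m)-2\psi(0)-2\psi(2m)>0,
$$
because $7^{-3/2}>\frac1{19}>\frac1{64}+\frac1{41}>16^{-3/2}+12^{-3/2}$. So $H-h$ increases with $|u|$ and has integral zero. Its integral over any interval centered at $0$ is therefore nonpositive. Applied to the interval $I=\{H>a\}$, this gives
$$
 \int(H-a)_+=\int_I(H-a)\le\int_I(h-a)\le\int(h-a)_+ ,
$$
which is equivalent to the second assertion.
\end{proof}

\subsection{Nodes on lines}

For $0\le\ell<2m$ let
$$
 P_\ell(y)=(y+\pi\ell/m,\ y),\qquad P'_\ell(y)=(-y+\pi\ell/m,\ y).
$$
At $P_\ell(y)$ we have
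\begin{equation}\label{eq:signs}
 s_1=0,\qquad s_2=(-1)^\ell\sin2my,\qquad s_3=\sin2my .
\end{equation}
The reflection $x\mapsto-x$ exchanges $s_1$ with $s_2$, and gives similar formulas at $P'_\ell(y)$.

Let $Q=\lfloor h(0)/2\rfloor+1$. For $0\le q<Q$, let $m_q$ be the largest integer $j\in[0,m)$ with $h(j)\ge2q$. Then $m_q$ is nonincreasing in $q$, and $m_q+1=\frac12|\{h\ge2q\}|+O(1)$. Summing over $q$ gives
\begin{equation}\label{eq:rowsum}
 \sum_{q\ge a}(m_q+1)=\frac14\int(h-2a)_++O(m),
\end{equation}
uniformly for integers $a\ge0$.

Choose sets $I_q\subset\{0,\dots,m-1\}$ with $m_q+1$ elements. Choose also distinct heights $y_0,\dots,y_{Q-1}$ and distinct heights $y'_0,\dots,y'_{Q-1}$, none of them a zero of $\sin2my$. Put
$$
 X_q=\{P_\ell(y_q):\lfloor\ell/2\rfloor\in I_q\},\qquad
 X'_q=\{P'_\ell(y'_q):\lfloor\ell/2\rfloor\in I_q\}.
$$
Each of these sets consists of $2m_q+2$ points on a horizontal circle, and the parity of $\ell$ alternates along it. Finally, let
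$$
 \mathcal N=\{g\in\CT(L_3):\ g=0\text{ on }X_q\cup X'_q\text{ for all }q\}.
$$

\begin{lem}\label{lem:lines}
For every such choice, $r(\CV_E)\le\frac13|E|+2\dim\mathcal N+O(m)$.
\end{lem}

\begin{proof}
Let $W_q=\CV_E[X_*\cup X_0\cup\dots\cup X_{q-1}]$. We claim that for $f\in W_q$, written as in \eqref{eq:rep}, the functions $g_1$ and $\partial_yg_1$ vanish identically on the circles $y=y_0,\dots,y_{q-1}$. We prove this by induction, the case $q=0$ being empty.

Assume the claim for $q$ and write $g_1=\sum_je^{ijx}g_{1,j}(y)$. The frequencies of $g_{1,j}$ lie in an interval of length $h(j)$. Unless it vanishes identically, $g_{1,j}$ therefore has at most $h(j)$ zeros, counted with multiplicity. Since it has $q$ double zeros,
\begin{equation}\label{eq:degree}
 g_{1,j}=0\qquad\text{whenever }h(j)<2q .
\end{equation}
So for $q<Q$ the functions $g_1$ and $\partial_yg_1$ have degree at most $m_q$ in $x$.

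The values of trigonometric polynomials of degree $m_q$ at $2m_q+2$ distinct points satisfy a linear relation, unique up to a factor, whose coefficients are nonzero and alternate in sign. To see the alternation, apply the relation to a polynomial with simple zeros at all the points except two adjacent ones. By \eqref{eq:signs},
$$
 f(P_\ell(y_q))=(-1)^\ell\sin^2(2my_q)\,g_1(P_\ell(y_q)).
$$
The two alternations cancel, so that \emph{$X_q$ is the node set of a null rule for $W_q$}.

Now let $f\in W_{q+1}$. Along the curve $y\mapsto P_\ell(y)$ we have $f=s_2s_3g_1$. Hence both $g_1$ and $(\partial_x+\partial_y)g_1$ vanish on $X_q$. Since $X_q$ has $2m_q+2$ points, $g_1$ vanishes on the whole circle $y=y_q$, and so does $\partial_xg_1$. It follows that $\partial_yg_1$ vanishes on $X_q$, and thus on the whole circle. This completes the induction.

By \eqref{eq:degree} with $q=Q$, we have $g_1=0$ for $f\in W_Q$. We continue with $X'_0,\dots,X'_{Q-1}$. By symmetry, each of these sets carries a null rule for the space left by the preceding sets, and in the final space $W'$ we also have $g_2=0$. Thus every $f\in W'$ equals $s_1s_2g_3$. At a point of $X_q$ or $X'_q$, exactly one of $s_1$ and $s_2$ vanishes, and its gradient does not. So $\nabla f=0$ forces $g_3=0$ there, which shows that $\dim W'\le\dim\mathcal N$.

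Apply Lemma \ref{lem:stack}(ii) to $X_*$ and to each of the $2Q$ sets in turn, and then apply part (i) to $W'$. By \eqref{eq:rowsum} with $a=0$,
$$
 r(\CV_E)\le8m^2+2\sum_q(2m_q+2)+2\dim\mathcal N=8m^2+A+2\dim\mathcal N+O(m).
$$
Since $8m^2+A=\frac13|E|$, the lemma follows.
\end{proof}

\subsection{The third lens}

The sets $X_q$ and $X'_q$ contain $A+O(m)$ points in all, and this is also the dimension of $\CT(L_3)$. Theorem \ref{thm:ellipse} follows from Lemma \ref{lem:lines} and the next lemma, which says that almost all of these points can be made to impose independent conditions.

\begin{lem}\label{lem:third}
The sets $I_q$ and the heights can be chosen so that $\dim\mathcal N=O(m)$.
\end{lem}

\begin{proof}
For $g\in\CT(L_3)$ and a residue class $\gamma$ modulo $2m$, define
$$
 F_\gamma(y)=\sum_{j\in\gamma}\sum_k\wh g(j,k)e^{i(k+j)y},\qquad
 \widetilde F_\gamma(y)=\sum_{j\in\gamma}\sum_k\wh g(j,k)e^{i(k-j)y}.
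$$
With $\omega=e^{i\pi/m}$,
\begin{equation}\label{eq:classes}
 g(P_\ell(y))=\sum_\gamma\omega^{\gamma\ell}F_\gamma(y),\qquad
 g(P'_\ell(y))=\sum_\gamma\omega^{\gamma\ell}\widetilde F_\gamma(y).
\end{equation}
Let $H_\gamma$ be the number of integer points $(j,k)\in L_3$ with $j\in\gamma$. If $\gamma$ contains $u+m$, where $|u|\le m$, then $H_\gamma=H(u)+O(1)$. Since $|k|<m$ on $L_3$, the $H_\gamma$ frequencies of $F_\gamma$ are distinct, and so are those of $\widetilde F_\gamma$.

\smallskip\noindent{\it Step 1. Two base heights.}
Fix $y^*$ with $\sin2my^*\ne0$. We can choose $y^{**}$, with $\sin 2my^{**}\ne0$, so that for all $\gamma$ and all integers $\kappa\ge H_\gamma/2$:
\begin{equation}\label{eq:transversal}
\begin{gathered}
 \text{if $F_\gamma$ vanishes to order $\kappa$ at $y^*$ and $\widetilde F_\gamma$ vanishes to order $\kappa$ at $y^{**}$,}\\
 \text{then $\wh g(j,k)=0$ for all $j\in\gamma$ and all $k$.}
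\end{gathered}
\end{equation}
Indeed, by the Vandermonde determinant, the first condition leaves a space of coefficients of dimension $(H_\gamma-\kappa)_+\le\kappa$. The corresponding functions $\widetilde F_\gamma$ form a space of analytic functions of the same dimension, whose Wronskian does not vanish identically. It suffices to take $y^{**}$ outside the zeros of these finitely many Wronskians.

\smallskip\noindent{\it Step 2. A determining set of jets.}
Arrange the numbers $H_\gamma$ as $H_{(0)}\ge\dots\ge H_{(2m-1)}$, and put $t_i=\lceil H_{(2i)}/2\rceil$ for $0\le i<m$. Suppose that, for every $\ell$,
\begin{equation}\label{eq:jets}
 g\circ P_\ell\text{ at }y^*\text{ and }g\circ P'_\ell\text{ at }y^{**}\text{ vanish to order }t_{\lfloor\ell/2\rfloor}.
\end{equation}
We show that $g=0$. Assume inductively that every $F_\gamma$ vanishes to order $\kappa$ at $y^*$ and every $\widetilde F_\gamma$ vanishes to order $\kappa$ at $y^{**}$; this is trivial for $\kappa=0$. By \eqref{eq:transversal}, only the classes with $H_\gamma>2\kappa$ can contribute to $g$. Let $b$ be their number. For $\ell<b$ we have $t_{\lfloor\ell/2\rfloor}>\kappa$, so \eqref{eq:classes} and \eqref{eq:jets} give
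$$
 \sum_{\gamma:\,H_\gamma>2\kappa}\omega^{\gamma\ell}F_\gamma^{(\kappa)}(y^*)=0,\qquad 0\le\ell<b .
$$
This is a nonsingular Vandermonde system. Hence $F_\gamma^{(\kappa)}(y^*)=0$ for all $\gamma$, and in the same way $\widetilde F_\gamma^{(\kappa)}(y^{**})=0$. The induction continues, and for large $\kappa$ we obtain $g=0$.

\smallskip\noindent{\it Step 3. The choice of $I_q$.}
We use the flow argument behind the Gale--Ryser theorem \cite{Gale}. Consider the $0$--$1$ matrices whose $q$th row sum is at most $m_q+1$ and whose $i$th column sum is at most $t_i$. By the max-flow min-cut theorem, the largest number of ones in such a matrix is
$$
 \min_{0\le a\le Q}\Big(\sum_{q\ge a}(m_q+1)+\sum_i\min\{a,t_i\}\Big).
$$
Uniformly in $a$,
$$
 \sum_i\min\{a,t_i\}=\frac14\int\min\{2a,H\}+O(m).
$$
Together with \eqref{eq:rowsum} and Lemma \ref{lem:majorize}, this shows that the minimum is at least $\frac14A-O(m)=\sum_it_i-O(m)$.

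Take an extremal matrix, add ones until the $q$th row has exactly $m_q+1$ of them, and let $I_q$ be the support of that row. The numbers $n_i=\#\{q:i\in I_q\}$ then satisfy
\begin{equation}\label{eq:deficit}
 \sum_i(t_i-n_i)_+=O(m).
\end{equation}

\smallskip\noindent{\it Step 4. The choice of heights.}
Let $y_q=y^*+\eta q$ and $y'_q=y^{**}+\eta q$ with small $\eta>0$. The conditions that define $\mathcal N$ say that each of $g\circ P_\ell$ and $g\circ P'_\ell$ vanishes at $n_{\lfloor\ell/2\rfloor}$ distinct heights. Write these conditions in terms of divided differences. As $\eta\to0$ they converge to the conditions \eqref{eq:jets}, with $n_i$ in place of $t_i$. By Step 2 and \eqref{eq:deficit}, the solution space of the limiting system has dimension $O(m)$. The rank of a matrix is lower semicontinuous, so $\dim\mathcal N=O(m)$ for small $\eta$.
\end{proof}

\subsection{Periodic rules in the plane}

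From now on $\Omega$ denotes either the closed unit disk or the set $\{|\xi_1|+|\xi_2|\le1\}$.

\begin{prop}\label{prop:model}
For every $\ve>0$ there is a periodic measure $\nu=\sum_{z\in Z}\nu_z\delta_z$ on $\RR^2$, with $\nu_z>0$, such that
\begin{enumerate}
\item[(i)] the number of points of $Z$ per unit area is at most $(\frac13+\ve)|\Omega|/(2\pi)^2$;
\item[(ii)] the spectrum of $\nu-\d u$ does not meet $\Omega$;
\item[(iii)] if $f$ has polynomial growth and spectrum in $\Omega$, and if $f=0$ and $\nabla f=0$ on $Z$, then $f=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a small $\eta>0$, and take the regular null rule of Theorem \ref{thm:ellipse} or of Proposition \ref{prop:square} for a large $m$. Make a linear change of variables that maps the ellipse, or the square, onto the interior $\Omega'$ of $(1+\eta)\Omega$. Then $\ZZ^2$ becomes a lattice $\Gamma_m$ of mesh $O(1/m)$. The rule becomes a periodic measure $\nu$, which we normalize to have mean one. Property (ii) holds because the rule is a null rule, and (i) holds if $\eta$ is small and $m$ is large.

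Let $f$ be as in (iii). Let $\psi\ne0$ be a Schwartz function with spectrum in $\frac\eta3\Omega$, and let $\xi\in\frac\eta3\Omega$. The periodization of $f(u)\psi(u)e^{i\xi\cdot u}$ is a trigonometric polynomial with frequencies in $\Gamma_m\cap\Omega'$ and with double zeros on $Z$. Integration against $\nu$ shows that its mean is zero. By regularity, its real and imaginary parts vanish. Thus $\wh{f\psi}=0$ on $\Gamma_m-\xi$. For large $m$ these sets cover the plane, so that $f\psi=0$. Since $\psi$ is analytic, $f=0$.
\end{proof}

\section{Cubature rules for doubling measures}\label{sec:transfer}

Let $M=\SS^2$ or $\TT^2$, with area measure $\sigma$. On $\SS^2$, let $\CP_n$ be the space of spherical polynomials of degree at most $n$, and let $\Omega$ be the unit disk. On $\TT^2$, let $\CP_n$ be the space of real trigonometric polynomials with frequencies $|j|+|k|\le n$, and let $\Omega=\{|\xi_1|+|\xi_2|\le1\}$. In both cases
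\begin{equation}\label{eq:dim}
 \dim\CP_n=(1+o(1))\frac{|\Omega|\,\sigma(M)}{(2\pi)^2}\,n^2 .
\end{equation}
Let $G$ be a finite subgroup of $O(3)$ in the first case, and a group of sign changes of the coordinates in the second.

\begin{thm}\label{thm:invariant}
Let $\mu$ be a $G$-invariant doubling measure on $M$ whose density is positive almost everywhere. Then $\mu$ has $G$-invariant positive cubature rules that are exact on $\CP_n$ and whose nodes form at most $(\frac13+o(1))\dim\CP_n/|G|$ orbits.
\end{thm}

The first subsection collects the local estimates. An approximate rule is built in the second, and it is made exact in the third. Throughout, we fix $\ve\in(0,\frac12)$ and the measure $\nu$ of Proposition \ref{prop:model}. The constants $c$ and $C$ may depend on $\mu$, $G$ and $\nu$, but not on the parameters $\delta$, $L$, $\tau$ and $n$ introduced below.

\subsection{A maximal function and local limits}

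By the doubling property there is $\alpha>0$ such that $\mu(B(x,tr))\le Ct^\alpha\mu(B(x,r))$ for $t\ge1$. Put $\beta=\alpha+1$. Summation over dyadic annuli gives
\begin{equation}\label{eq:integral}
 \int_M(1+n\,\sd(x,y))^{-\beta}\,\d\mu(x)\le C\mu(B(y,1/n)).
\end{equation}
For $p\in\CP_n$ we use the maximal function of \cite{Dai,Xu} and the norm that it defines:
$$
 p^*(x)=\max_{y\in M}|p(y)|(1+n\,\sd(x,y))^{-\beta},\qquad \|p\|=\int_Mp^*\,\d\mu .
$$
Note that $p^*(y)\le(1+n\,\sd(x,y))^\beta p^*(x)$.

The restriction of $p$ to a geodesic of unit speed has spectrum in $[-n,n]$. It therefore equals its convolution with $n\kappa(n\,\cdot)$, where $\kappa$ is a fixed Schwartz function with $\wh\kappa=1$ near $[-1,1]$. Differentiating, we obtain the Bernstein inequality
\begin{equation}\label{eq:bernstein}
 |\nabla^kp(x)|\le C_kn^kp^*(x),\qquad k\ge1 .
\end{equation}

A \emph{chart} is the exponential map $\Phi:\RR^2\to M$ at some point, written in an orthonormal frame; on $\TT^2$ the frame is taken along the coordinate axes. Charts are $1$-Lipschitz, and $g\circ\Phi$ is a chart for $g\in G$. Let $\CF$ be the set of real functions $f$ on $\RR^2$ with spectrum in $\Omega$ and $|f(u)|\le(1+|u|)^\beta$. The convolution argument above shows that $\CF$ is compact for local uniform convergence of all derivatives.

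\begin{lem}\label{lem:local}
Let $R,\tau>0$. For all sufficiently large $n$ the following holds. If $\Phi$ is a chart, $|b|\le1$, $p\in\CP_n$ and $p^*(\Phi(b))\le1$, then $u\mapsto p(\Phi(b+u/n))$ is within $\tau$ of an element of $\CF$ in the $C^1$ norm on $\{|u|\le R\}$.
\end{lem}

\begin{proof}
These functions are bounded by $(1+|u|)^\beta$, and their derivatives are locally bounded by \eqref{eq:bernstein}. So it suffices to show that every limit $f$ of a sequence of them, as $n\to\infty$, has spectrum in $\Omega$. On $\TT^2$ this is obvious.

On $\SS^2$, fix $u,v\in\RR^2$. Locally uniformly in $t$, the curve $t\mapsto\Phi(b+(u+tv)/n)$ is within $o(1/n)$ of the geodesic with the same initial position and velocity, whose speed is at most $|v|/n$. Along this geodesic, $p$ has spectrum in $[-|v|,|v|]$ and is bounded by $(1+|u|+|tv|)^\beta$. Hence $t\mapsto f(u+tv)$ has spectrum in $[-|v|,|v|]$. As $u$ is arbitrary, the spectrum of $f$ lies in the strip $|\xi\cdot v|\le|v|$. The intersection of these strips is $\Omega$.
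\end{proof}

Fix a nonnegative $\phi\in C_c^\infty((-1,1)^2)$ with $\sum_{i\in\ZZ^2}\phi(\cdot-i)=1$.

\begin{lem}\label{lem:nu}
There are $R_0\ge1$ and $c_0>0$ such that, for every translate $\nu'$ of $\nu$ and every $f\in\CF$:
\begin{enumerate}
\item[(i)] if $|f(0)|\ge\frac12$, then $|f(z)|+|\nabla f(z)|\ge c_0$ at some atom $z$ of $\nu'$ with $|z|\le R_0$;
\item[(ii)] for $L\ge1$, $\ \big|\int\phi(u/L)f(u)\,(\d\nu'(u)-\d u)\big|\le C/L$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $\CF$ and the set of translates of $\nu$ are compact. If (i) failed, a limit would contradict Proposition \ref{prop:model}(iii).

For (ii), write $\nu'-\d u=\sum_\lambda a_\lambda e^{i\lambda\cdot u}\,\d u$, where $|a_\lambda|\le1$ and $\lambda$ runs over the points of a lattice outside $\Omega$. Choose an even Schwartz function $\kappa$ such that $\wh\kappa=1$ near $\Omega$ and the support of $\wh\kappa$ is compact and contains no such $\lambda$. Since $f=f*\kappa$,
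$$
 \int\phi(u/L)f(u)e^{i\lambda\cdot u}\,\d u=\int fg_\lambda,\qquad
 \wh{g_\lambda}(\xi)=\wh\kappa(\xi)L^2\wh\phi(L(\xi-\lambda)).
$$
On the support of $\wh\kappa$ we have $|\xi-\lambda|\ge c|\lambda|$. Hence each derivative of $\wh{g_\lambda}$ is $O(L^{-1}|\lambda|^{-3})$, and so is $\int(1+|u|)^\beta|g_\lambda|$. Summation over $\lambda$ proves (ii).
\end{proof}

\subsection{An approximate rule}

We call a list of nodes and weights \emph{symmetric} if $G$ acts freely on its index set, compatibly with the nodes and preserving the weights.

\begin{prop}\label{prop:approx}
For every sufficiently small $\delta>0$ and all $n\ge n(\delta)$, there is a symmetric list of nodes $x_j\in M$ and weights $w_j>0$, of length at most $(\frac13+C_*\ve)\dim\CP_n$, such that for all $p\in\CP_n$
\begin{gather}
 \sum_jw_jp^*(x_j)\le C\|p\|,\label{eq:upper}\\
 \Big|\int_Mp\,\d\mu-\sum_jw_jp(x_j)\Big|\le C\delta\|p\|,\label{eq:error}\\
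 \|p\|\le C\sum_jw_j\big(|p(x_j)|+n^{-1}|\nabla p(x_j)|\big).\label{eq:MZ}
\end{gather}
Here $C_*$ depends only on $|G|$.
\end{prop}

\begin{proof}
Given $\delta$, we choose in turn a family of charts, a large number $L$, a small number $\tau$, and finally $n$.

\smallskip\noindent{\it Step 1. Good squares.}
The points of $M$ with a nontrivial stabilizer form a closed null set. By Vitali's covering theorem, there are finitely many pairs $(\Phi,U)$, each consisting of a chart and a disk $U$ of radius at most $1$ centered at $0$, with the following properties. The sets $\Phi(U)$ have disjoint closures and cover $M$ except for an area $\ve\delta^2$. The pairs are permuted freely by $G$. Finally, $\sd(\Phi b,\Phi b')\ge|b-b'|/(1+\ve)$ on $U$.

For such a pair, let $\mu_\Phi$ be the pull-back of $\mu$ to $U$. For $i\in\ZZ^2$ put
$$
 b_i=Li/n,\qquad Q_i=b_i+[-L/n,L/n]^2,\qquad \chi_i(b)=\phi(nb/L-i).
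$$
Call $Q_i$ \emph{good} if $Q_i\subset U$ and there is $c_i>0$ such that the total variation of $\mu_\Phi-c_i\,\d b$ on $Q_i$ is at most $\tau c_in^{-2}$. We use the same numbers $c_i$ in charts related by $G$. Let $L\ge4$ and $\tau\le\frac1{10}$. By comparison with a disk of radius $1/(2n)$ inside $Q_i$, the doubling property gives
\begin{equation}\label{eq:ci}
 c_in^{-2}\sim\mu(B(\Phi(b),1/n)),\qquad b\in Q_i,\quad Q_i\text{ good}.
\end{equation}

Let $\chi$ be the sum of the $\chi_i$ over all good squares in all charts, regarded as a function on $M$. It is $G$-invariant, takes values in $[0,1]$, and has Lipschitz constant at most $Cn/L$. By Lebesgue's differentiation theorem and the positivity of the density, almost every $b\in U$ has the following property: for all large $n$, every square within distance $4/n$ of $b$ is good. Hence, for large $n$, the $(2/n)$-neighborhood of $\{\chi<1\}$ has area at most $2\ve\delta^2$.

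\smallskip\noindent{\it Step 2. The nodes.}
The nodes of the \emph{first kind} are the points $\Phi(z/n)$ with $z\in Z$ and $z/n\in U$, in all charts, with the weights
$$
 \nu_z\,n^{-2}\sum_{Q_i\text{ good}}c_i\chi_i(z/n).
$$
By \eqref{eq:ci}, the weight of such a node $x_j$ satisfies
\begin{equation}\label{eq:weights}
 w_j\sim\chi(x_j)\,\mu(B(x_j,1/n)).
\end{equation}

For the nodes of the \emph{second kind}, take a maximal $\delta/n$-separated subset of $M$ with its Voronoi partition. Give each of its points the weight $\int(1-\chi)\,\d\mu$, the integral being over the cell of that point. Then replace this rule by the average of its $|G|$ images under $G$. Nodes of weight zero are discarded.

The resulting list is symmetric. Since $|U|\le(1+\ve)^2\sigma(\Phi(U))$, Proposition \ref{prop:model}(i) and \eqref{eq:dim} bound the number of nodes of the first kind by
$$
 (1+o(1))(1+\ve)^2(\tfrac13+\ve)\dim\CP_n .
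$$
A Voronoi cell has diameter at most $2\delta/n$ and area at least an absolute constant times $\delta^2/n^2$. By Step 1, the number of nodes of the second kind is therefore at most an absolute constant times $|G|\ve n^2$. This proves the bound on the length.

\smallskip\noindent{\it Step 3. Proof of \eqref{eq:upper} and \eqref{eq:error}.}
The values of $p^*$ on a ball of radius $1/n$ are comparable. So the nodes of the second kind contribute at most $C\|p\|$ to \eqref{eq:upper}. The same holds for those of the first kind by \eqref{eq:weights}, because the balls $B(x_j,1/n)$ around them have bounded overlap.

By \eqref{eq:bernstein}, the nodes of the second kind reproduce $\int p\,(1-\chi)\,\d\mu$ with an error of at most $C\delta\|p\|$. For a good square $Q_i$, consider
$$
 e_i=\Big|\int\chi_i\,(p\circ\Phi)\,\d\mu_\Phi-c_in^{-2}\sum_{z\in Z}\nu_z\chi_i(z/n)\,p(\Phi(z/n))\Big| .
$$
We first replace $\mu_\Phi$ by $c_i\,\d b$. We then replace $p(\Phi(b_i+u/n))/p^*(\Phi(b_i))$ by the function $f\in\CF$ that Lemma \ref{lem:local} provides for $R=2L$, and apply Lemma \ref{lem:nu}(ii). This gives
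$$
 e_i\le C\big(\tau L^\beta+\tau L^2+L^{-1}\big)\,c_in^{-2}\,p^*(\Phi(b_i)).
$$
Take $L\ge1/\delta$ and $\tau\le\delta L^{-\beta-2}$. By \eqref{eq:ci}, $e_i$ is then at most $C\delta$ times the integral of $p^*$ over $B(\Phi(b_i),1/n)$. These balls are disjoint for large $n$, and \eqref{eq:error} follows.

\smallskip\noindent{\it Step 4. Proof of \eqref{eq:MZ}.}
We take $L$ so large that $\chi$ varies by at most $\frac14$ on every ball of radius $R_0/n$. Write $S_j=w_j(|p(x_j)|+n^{-1}|\nabla p(x_j)|)$. Fix $x\in M$, and let $y$ be a point at which the maximum defining $p^*(x)$ is attained. Then $p^*(y)=|p(y)|$. We claim that
\begin{equation}\label{eq:claim}
 \mu(B(y,1/n))\,|p(y)|\le C\sum_{\sd(x_j,y)\le R_0/n}S_j .
\end{equation}
We may assume that $|p(y)|=1$.

Suppose first that $\chi(y)\ge\frac12$. Then $y=\Phi(b)$ with $b\in U$ for one of the charts. Apply Lemma \ref{lem:local} with $R=R_0$ and tolerance $\min\{\frac12,\frac{c_0}4\}$, followed by Lemma \ref{lem:nu}(i). We obtain $z\in Z$ with $|z-nb|\le R_0$ such that $|p|+n^{-1}|\nabla p|\ge c_0/2$ at $\Phi(z/n)$. Since $\chi\ge\frac14$ there, this point is a node of the first kind. By \eqref{eq:weights} its weight is at least $c\,\mu(B(y,1/n))$, and \eqref{eq:claim} follows.

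Suppose next that $\chi(y)<\frac12$. By \eqref{eq:bernstein}, there is $c_1\in(0,1)$ such that $|p|\ge\frac12$ on $B(y,c_1/n)$. Moreover, $1-\chi\ge\frac14$ on this ball. If $\delta<c_1/4$, the nodes of the second kind in the ball have total weight at least $\frac14\mu(B(y,c_1/(2n)))$. The doubling property again gives \eqref{eq:claim}.

From \eqref{eq:claim} and the doubling property,
$$
 p^*(x)=\frac{|p(y)|}{(1+n\,\sd(x,y))^{\beta}}
 \le C\sum_j\frac{S_j}{\mu(B(x_j,1/n))\,(1+n\,\sd(x,x_j))^{\beta}} .
$$
Integrating in $x$ and using \eqref{eq:integral}, we obtain \eqref{eq:MZ}.
\end{proof}

\subsection{Correction of the rule}

The decisive feature of Proposition \ref{prop:approx} is that $C$ does not depend on $\delta$. We combine it with the iteration of Graves \cite{Graves}.

\begin{proof}[Proof of Theorem \ref{thm:invariant}]
Consider the vectors $e=(a_j,v_j)_j$, where $a_j\in\RR$ and $v_j$ is tangent to $M$ at $x_j$, with the norm $|e|=\max_j\max\{|a_j|,|v_j|\}$. Define $F(e)\in\CP_n^*$ by
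$$
 F(e)(p)=\sum_jw_j(1+a_j)\,p\big(\exp_{x_j}(v_j/n)\big).
$$
We give $\CP_n^*$ the norm dual to $\|\cdot\|$ and regard $\mu$ as one of its elements. For a suitable constant $C_1\ge1$, the following hold.
\begin{enumerate}
\item[(a)] $\|\mu-F(0)\|\le C_1\delta$. This is \eqref{eq:error}.
\item[(b)] $\|DF(e)-DF(0)\|\le C_1|e|$ for $|e|\le\frac12$. This follows from \eqref{eq:bernstein} and \eqref{eq:upper}.
\item[(c)] Every $\Lambda\in\CP_n^*$ equals $DF(0)e$ for some $e$ with $|e|\le C_1\|\Lambda\|$. This is the dual form of \eqref{eq:MZ}, since the sum there is the norm of $DF(0)^*p$.
\end{enumerate}
The map $F$ is $G$-equivariant and both norms are invariant. If $\Lambda$ is invariant, averaging over $G$ shows that $e$ in (c) can be taken invariant.

Let $t=1/(2C_1^2)$, and fix $\delta$ so small that $2C_1^2\delta\le t$. Set $e_0=0$ and $e_{k+1}=e_k+d_k$, where $d_k$ is an invariant solution of $DF(0)d_k=\mu-F(e_k)$ given by (c). As long as $|e_k|,|e_{k+1}|\le t$, property (b) yields
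$$
 \|\mu-F(e_{k+1})\|\le C_1t\,|d_k|\le\tfrac12\|\mu-F(e_k)\| .
$$
By induction, $|d_k|\le2^{-k}C_1^2\delta$ and $|e_k|\le t$ for all $k$. So $e_k$ converges to an invariant vector $e$ with $F(e)=\mu$ and $|e|\le\frac12$. This is an exact invariant rule with positive weights. Its nodes form at most $(\frac13+C_*\ve)\dim\CP_n/|G|$ orbits, and $\ve$ is arbitrary.
\end{proof}

\section{The sphere, the conic surface and planar domains}\label{sec:domains}

We now return to the five domains. The first subsection proves the upper bound and the second proves that it is sharp.

\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\widetilde\mu$ be the $G$-invariant measure on $M$ whose image under $\pi$ is $\mu$. The preimage of $B(\pi u,r)$ is the union of the balls $B(gu,r)$, so that
$$
 \widetilde\mu(B(u,r))\le\mu(B(\pi u,r))\le|G|\,\widetilde\mu(B(u,r)).
$$
Hence $\widetilde\mu$ is doubling. Its density is positive almost everywhere, because $\pi$ is a local diffeomorphism outside a closed null set.

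Let $k=2$ for the triangle and the conic surface, and let $k=1$ otherwise. If $p\in\Pi_n(K)$, then $p\circ\pi\in\CP_{kn}$. Apply Theorem \ref{thm:invariant} to $\widetilde\mu$ and $\CP_{kn}$. The image of the resulting rule under $\pi$ is a positive rule of degree $n$ for $\mu$, with one node for each orbit.

The dimension of $\Pi_n(K)$ is $(n+1)^2$ for the sphere and the conic surface, and $\frac12(n+1)(n+2)$ for the three planar domains. By \eqref{eq:dim}, it equals $(1+o(1))\dim\CP_{kn}/|G|$ in every case. This completes the proof.
\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
If $w$ is positive and continuous, then Theorem \ref{thm:main} applies to $w\mu$. For the lower bound, let $\Sigma_n\subset\Pi_n(K)^*$ be the set of linear combinations of fewer than $\frac13\dim\Pi_n(K)$ point evaluations. It is a semialgebraic set of dimension less than $\dim\Pi_n(K)$, so its closure is nowhere dense.

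The linear map from $C(K)$ to $\Pi_n(K)^*$ that sends $w$ to the functional $p\mapsto\int pw\,\d\mu$ is continuous and onto, and hence open. The preimage of $\overline{\Sigma_n}$ is therefore closed and nowhere dense. By Baire's theorem, the positive functions that avoid all these preimages form a dense $G_\delta$ subset of the positive continuous functions. For each of them, $N_n(w\mu)\ge\frac13\dim\Pi_n(K)$ for all $n$.
\end{proof}

\begin{rem}
For the conic surface, Theorem \ref{thm:main} applies to all the weights $t^\beta(1-t)^\gamma$ with $\beta>-2$ and $\gamma>-1$, which were shown to be doubling in \cite{Xu}. For the square, it shows that Huang's lower bound \cite{Huang}, quoted in the introduction, is the exact asymptotic value for his weight.
\end{rem}

\begin{rem}
The lower bound in Theorem \ref{thm:generic} is generic and not universal, as the Chebyshev weight shows. For a given measure, such as the area measure on the sphere, we do not decide whether fewer than $\frac13\dim\Pi_n$ nodes might suffice asymptotically. In dimension $d\ge3$ the parameter count suggests the constant $1/(d+1)$. Lemma \ref{lem:stack} and the arguments of Section \ref{sec:transfer} make no essential use of the dimension, but the proof of Theorem \ref{thm:ellipse} does, and we leave that case open.
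\end{rem}

\end{document}
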